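# Regularity of Diophantine quadruples from five squares, and over imaginary quadratic rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** He, Pintér, Togbé and Yang proved that a family of Diophantine triples $\{1,b,c\}$ has only regular extensions, and this has recently been shown for all triples of positive integers. We prove that, with finitely many exceptions, the square condition on the two smallest elements can be dropped, as Cipu, Dujella and Fujita conjectured. We also determine all large irregular $D(n)$-quadruples in all imaginary quadratic rings, and all nonconstant irregular Diophantine quadruples in $\mathbb C[X]$.

## 1. Introduction

Let $n\neq0$ belong to an integral domain. A *$D(n)$-tuple* is a set of nonzero elements in which the product of any two, increased by $n$, is a square. For $n=1$ it is called *Diophantine*. A $D(n)$-quadruple $\{a,b,c,d\}$ is *regular* if
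$$n(a+b-c-d)^2=4(ab+n)(cd+n).$$
For $n=1$ and positive integers $a<b<c<d$, this means
$$d=d_+=a+b+c+2abc+2\sqrt{(ab+1)(ac+1)(bc+1)}.$$

Baker and Davenport [2] proved that $d_+$ is the only extension of $\{1,3,8\}$, and Dujella and Pethő [8] treated all triples $\{1,3,c\}$. He, Pintér, Togbé and Yang [11] treated the triples $\{1,r^2-1,c_k^{(\pm)}\}$, where $c_k^{(\pm)}$ arises from $r^2\pm2r$ by repeated regular extension. In 2026, He and Togbé [12] showed that only finitely many Diophantine quadruples of positive integers are irregular. Dujella, Kazalicki and Slijepčević [7] then gave a computer-assisted proof that none is.

These results assume all six square conditions. Cipu, Dujella and Fujita [4] predicted that one of them is redundant, and proved this for $d<16c^3$.

**Conjecture.** *If $a<b<c<d$ are positive integers and $\{a,c,d\}$, $\{b,c,d\}$ are Diophantine triples, then $ab+1$ is a square.*

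Our first aim is to prove regularity under this weaker hypothesis.

**Theorem 1.** *There is an absolute constant $c_0$ with the following property. Let $a<b<c<d$ be positive integers with $c>c_0$, and suppose that*
$$ac+1,\quad bc+1,\quad ad+1,\quad bd+1,\quad cd+1$$
*are squares. Then $ab+1$ is a square and $d=d_+$. The Conjecture has at most finitely many counterexamples.*

Our second aim is to find how far regularity extends beyond $\mathbb Z$. Call a $D(n)$-quadruple *exceptional* if, for some $u,v$,
$$ab+n=u^2,\quad ac+n=v^2,\quad ad+n=(u+v)^2,\quad u^2+uv+v^2=a^2+\tfrac34n.\tag{1}$$

**Theorem 2.** *There is an absolute constant $\kappa$ with the following property. Let $\mathcal O$ be the ring of integers of any imaginary quadratic field, and let $0\ne n\in\mathcal O$. Every $D(n)$-quadruple in $\mathcal O$ with $|a|\le|b|\le|c|\le|d|$ and $|c|>(2|n|)^\kappa$ is regular or exceptional.*

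**Corollary.** *If $4\nmid n$, then $\mathcal O$ contains only finitely many irregular $D(n)$-quadruples. The same holds in $\mathbb Z$ for every $n\neq0$. In contrast, every $\mathcal O$ contains infinitely many irregular $D(4)$-quadruples.*

Regularity is known in $\mathbb Z[X]$ by Dujella and Fuchs [5] and in $\mathbb R[X]$ by Filipin and Jurasić [9]. Dujella and Jurasić [6] found an irregular family in $\mathbb C[X]$. We show that it is the only one.

**Theorem 3.** *A Diophantine quadruple in $\mathbb C[X]$ with a nonconstant element is regular or equals*
$$\Big\{a,\ \frac{p^2-1}a,\ \frac{\zeta_3p^2-1}a,\ \frac{\zeta_3^2p^2-1}a\Big\},\qquad a^2=-\tfrac34,\quad \zeta_3=e^{2\pi i/3},\quad p\in\mathbb C[X].$$

We have not computed $c_0$ or $\kappa$, so we do not settle the Conjecture for $c\le c_0$.

The analytic input is a bound $|d|\le|c|^{O(1)}$, proved in Section 4. For Diophantine quadruples of positive integers, [7] gives $\log d\ll(\log c)^{5/2}(\log\log c)^2$, and He [10] obtains a polynomial bound assuming two comparison statements from arithmetic tensor geometry. We use no result of [7], [10] or [12]. The rest of the proof develops the congruence method of [8] and the degree comparisons of [5, 6, 9]. Related descent arguments occur in [7, 12].

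## 2. The system of Pell equations

We compare orders of magnitude in a setting common to all three theorems. Let $R\supset\mathbb Q$ be an integrally closed domain in an algebraically closed valued field. Write $X\preceq Y$, or $X=O(Y)$, if $X/Y$ lies in the valuation ring, and $X\prec Y$ if it lies in the maximal ideal. Write $X\asymp Y$ if $X\preceq Y\preceq X$, and $X\sim Y$ if $X-Y\prec Y$.

We assume that the elements $\preceq1$ of $R$ form a field. Elements algebraic over it are called *constants*. Nonzero constants are $\asymp1$, and every $X\succ1$ is transcendental over the constants. "Linear" will mean of degree at most one with constant coefficients. We use two models.

* **(P)** $R=\mathbb C[X]$, with the valuation given by the degree.
* **(N)** Take a sequence of rings $\mathcal O_i$, each $\mathbb Z$ or an imaginary quadratic ring of integers, and $0\ne n_i\in\mathcal O_i$. Work in the ultrapower of $\mathbb C$ for a nonprincipal ultrafilter. Put $X\preceq Y$ if $|X_i|\le(2|n_i|)^C|Y_i|$ for some $C$ and almost all $i$. Let $R$ consist of the quotients $\xi/m$ with $\xi_i\in\mathcal O_i$, $m_i\in\mathbb Z_{>0}$ and $m\preceq1$. The assumption holds because $1/\xi=\bar\xi/|\xi|^2$.

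Given a nonzero constant $n\in R$, we divide the elements of a tuple and the associated square roots by $\sqrt n$. Then $n$ becomes $1$, and these quantities lie in $\mathcal M=n^{-1/2}R$. An element of $R$ or $\mathcal M$ is constant if it is $\preceq1$, and zero if it is $\prec1$. Hence, if $X,Y\in\mathcal M$ and $X^2-Y^2$ is a nonzero constant, then $X$ and $Y$ are constants.

The polynomial
$$\Phi(p,q,u,v)=(p+q-u-v)^2-4(pq+1)(uv+1)$$
is symmetric. Its zeros in the last variable, called the *roots of $(p,q,u)$*, are
$$v,v'=p+q+u+2pqu\pm2\sqrt{(pq+1)(pu+1)(qu+1)}.\tag{2}$$
They satisfy
$$vv'=(u-p-q)^2-4(pq+1),\qquad (pv+1)(pv'+1)=\big(p(q+u-p)+1\big)^2.\tag{3}$$

**Lemma 1.** *Let $p,q,u\in\mathcal M$ with $p,q\preceq u$ and $pq\succ1$. One root of $(p,q,u)$ is $\sim4pqu$. The other, called the small root, is $\preceq u/(pq)$, and is $\sim u/(4pq)$ if $p,q\prec u$. Also, whenever $\Phi(p,q,u,c)=0$ and $1,p,q,u\prec c$, we have $c\sim4pqu$.*

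*Proof.* Compare the sum and product of the roots. For the last assertion, expand $\Phi$. ∎

**Lemma 2.** *Let $p\ne0$ and $q$ be constants, $X\succ1$ and $\Phi(p,q,X,Y)=0$.*

(a) *$Y\sim\gamma X$, where $\gamma+1/\gamma=2+4pq$. If $q\neq0$, then $Y=\gamma X+O(1)$.*

(b) *$Y$ is linear in $X$ exactly when $p=q$ or $pq=-1$. In the latter case $Y=p+q-X$.*

(c) *$p=q$ if and only if $Y=\delta^2X+2\delta$ for a constant $\delta$. Then $2p=\delta-1/\delta$, $4p^2=(\gamma-1)^2/\gamma$ and $pY+1=\gamma(pX+1)$.*

(d) *Let $Y_1$ arise in the same way from $p_1,q_1,X$. If $Y$ is not linear in $X$ but $Y-\lambda Y_1$ is, with $\lambda$ constant, then $\{p,q\}=\{p_1,q_1\}$ and $\lambda=\pm1$. If $\lambda=1$, then $Y=Y_1$.*

*Proof.* Everything is read off from (2), except the "if" part of (c). There the identity $(p+q-X-Y)^2=4(pq+1)(\delta X+1)^2$ gives $p+q=\delta-1/\delta$ and $4pq=(\delta-1/\delta)^2$. ∎

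Now let $a\preceq b\preceq c\preceq d$ be distinct nonzero elements of $\mathcal M$ with $c\succ1$ and
$$ac+1=s^2,\quad bc+1=t^2,\quad ad+1=x^2,\quad bd+1=y^2,\quad cd+1=z^2,\tag{4}$$
where $s,t,x,y,z\in\mathcal M$. Then
$$az^2-cx^2=a-c,\qquad bz^2-cy^2=b-c.$$
For $(p,\sigma,x_0)=(a,s,x)$ or $(b,t,y)$, put $z_0=z$ and
$$z_{i+1}=\sigma z_i-cx_i,\qquad x_{i+1}=\sigma x_i-pz_i,\qquad d_i=\frac{z_i^2-1}c=\frac{x_i^2-1}p .$$
We call $(d_i)_{i\in\mathbb Z}$ the *$p$-chain*. The elements $x_i,z_i$ lie in $\mathcal M$ for even $i$ and in $R$ for odd $i$. The terms $d_{i\pm1}\in\mathcal M$ are the two roots of $(p,c,d_i)$, and
$$z_{i-2}=z_i+2cx_{i-1},\quad z_{i-2}+z_{i+2}=(4pc+2)z_i,\quad d_{i-1}+d_{i+1}=(4pc+2)d_i+2(p+c).\tag{5}$$

Write $X\equiv Y$ for $X-Y\in cR$. In that case $X-Y$ is a constant multiple of $c$ if it is $\preceq c$, and zero if it is $\prec c$. By (5), $z\equiv z_i$ for even $i$, and the second differences of $(d_i)$ are $\equiv2p$. Therefore
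$$d\equiv(M+1)d_i-Md_{i\pm1}+M(M+1)p,\qquad M=\pm i.\tag{6}$$

## 3. Gap principle

The next two lemmas are a version of the gap principle of [4].

**Lemma 3.** *Let $p,p',q,q',u,v,\zeta\in\mathcal M$ with $uv+1=\zeta^2\ne0$ and $\Phi(p,p',u,v)=\Phi(q,q',u,v)=0$. If $\{p,p'\}\ne\{q,q'\}$, then $p+p'-q-q'\succeq\zeta$.*

*Proof.* The element $(u+v-p-p')/(2\zeta)$ has square $pp'+1$, so it lies in $R$. The same holds for $q,q'$. If the two elements differ by something $\prec1$, they are equal. The two pairs then have the same sum and product. ∎

**Lemma 4.** *In the situation (4), if $\Phi(a,b,c,d)\ne0$ and $b\prec d$, then $d\succeq a^2c^3$.*

*Proof.* The small roots of $(a,c,d)$ and $(b,c,d)$ are $\preceq d/(ac)$, and $b\prec z$. Lemma 3 gives $d/(ac)\succeq z$. ∎

**Lemma 5.** *Let $p,X,Y,\sigma\in\mathcal M$ be nonzero, with $1\prec p\prec c$, $Y\preceq X\prec c$, $\Phi(p,X,Y,c)=0$ and $\sigma^2=pc+1$. Suppose that $\sigma=\lambda X+O(Y)+O(p)$ with $\lambda\in\mathbb Q^\times$. Then $Y$ is constant and, with $\gamma=\lambda^{-2}$,*
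$$4Y^2=(\gamma-1)^2/\gamma,\qquad X\sim4\gamma Yp^2.$$
*In particular, $Y^2+1$ is the square of a rational number.*

*Proof.* We have $c\sim4pXY$, so $\sigma\succ p,Y$. Hence $\sigma\sim\lambda X$ and $X\sim4\gamma Yp^2$. Let $c'$ be the other root of $(p,X,Y)$. By (3),
$$w=\frac{p(X+Y-p)+1}{\sigma}=\frac p\lambda+O(1/p)+O(1/Y)$$
satisfies $w^2=pc'+1$, so $w\in\mathcal M$. Thus $w_0=w-p/\lambda$ is a constant with $w_0^2-1\in p\mathcal M$, which forces $w_0=\pm1$. It follows that $Y$ is constant and $c'=\delta^2p+2\delta$ with $\delta=\pm1/\lambda$. The small root of $(Y,c',p)$ is constant, and Lemma 2(c) applies. ∎

## 4. An upper bound for the fourth element

In this section $n$ is not normalized, and $O,o,\ll$ have their usual meaning, with absolute constants. We write $h$ for the absolute logarithmic height. The *size* of an algebraic number is the largest modulus of its conjugates.

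**Proposition 1.** *There is an absolute constant $\kappa_0$ with the following property. Let $\mathcal O$ and $n$ be as in Theorem 2. Let $a,b,c\in\mathcal O$ be distinct and nonzero, with $|a|,|b|\le|c|$ and $|c|>(2|n|)^{\kappa_0}$. If $d\in\mathcal O$ and $ac+n$, $bc+n$, $ad+n$, $bd+n$, $cd+n$ are squares $s^2,t^2,x^2,y^2,z^2$ in $\mathcal O$, then $|d|\le|c|^{\kappa_0}$.*

We use the Thue–Siegel method with Roth's generalized Wronskians. The gain comes from a large common divisor of two numbers $\alpha-1$ and $\beta-1$, a theme of [3]. Step 3 is related to the height bounds of [1].

Suppose the proposition is false, and put $H=\log|c|$. There is then a sequence of examples with $\log(2|n|)=o(H)$ and $H=o(\log|d|)$. Put
$$\alpha=\frac{s+\sqrt a\sqrt c}{s-\sqrt a\sqrt c},\quad \beta=\frac{t+\sqrt b\sqrt c}{t-\sqrt b\sqrt c},\quad u=\frac{z\sqrt a-x\sqrt c}{z\sqrt a+x\sqrt c},\quad v=\frac{z\sqrt b-y\sqrt c}{z\sqrt b+y\sqrt c}.$$
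Choose the signs of $s,t,x,y$ so that $|\alpha|,|\beta|\ge1\ge|u|,|v|$. Then $|c|^{1/2}\le|\alpha|,|\beta|\le|c|^3$, so $h(\alpha)\gg H$. Both $\log|1/u|$ and $\log|1/v|$ equal $\log|d|+O(H)$. The numbers
$$n(\alpha-1)/\sqrt c,\quad n(\beta-1)/\sqrt c,\quad n(a-c)u,\quad n(b-c)v\tag{7}$$
are algebraic integers.

Choose integers $m,l$ with $1\le|u\alpha^m|<|\alpha|$ and $1\le|v\beta^l|<|\beta|$. Conjugation over $\mathcal O$ fixes or inverts each of $\alpha,\beta,u\alpha^m,v\beta^l$, so all four have size at most $|c|^3$. Put $N=\min(m,l)$. Then $N\to\infty$ and $m,l\ll N$.

Let $\theta=\frac{b(c-a)}{a(c-b)}\neq0,1$ and $\lambda=\frac{u+1}{v+1}$. The identity $(u+1)^2/u=4az^2/(n(a-c))$ and its analogue for $v$ give $u=\theta\lambda^2v$. Hence $u=U(\lambda)$ and $v=V(\lambda)$, where
$$U(Z)=\frac{\theta Z(Z-1)}{\theta Z-1},\qquad V(Z)=\frac{Z-1}{Z(\theta Z-1)}.$$
Since $h(u)\gg NH$ and $h(\theta)\ll H$, we have $h(\lambda)\gg NH$.

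Call a polynomial in $\mathcal O[X,Y,Z]$ *admissible* if it is nonzero, has degree $O(N)$ in $X,Y$ and $O(1)$ in $Z$, and has coefficients of size $e^{o(NH)}$.

**Lemma 6.** *Let $Q$ be admissible, and let $Q(X,Y,\lambda)$ vanish at $(\alpha,\beta)$ to order at least $N$. Then some admissible $W\in\mathbb Z[X,Y]$ vanishes there to order at least $N/2$. If $Q$ does not involve $Y$, neither does $W$.*

*Proof.* Multiplying by the complex conjugate polynomial, we may assume $Q=\sum Q_iZ^i$ with $Q_i\in\mathbb Z[X,Y]$. Since $h(\lambda)\gg NH$, the polynomial $Q(X,Y,\lambda)$ is not zero. Choose a basis of the span of the $Q_i$ from among them. Let $W$ be a nonzero generalized Wronskian of this basis, which involves derivatives of order $O(1)$. Passing to a basis that contains $Q(X,Y,\lambda)$ multiplies $W$ by a nonzero scalar. So $W$ vanishes to order at least $N-O(1)$. ∎

*Proof of Proposition 1.* For a bounded integer $D$ and polynomials $P_{ij}\in\mathbb Z[X,Y]$ of degree less than $N$ in each variable, consider
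$$F=\sum_{0\le i,j<D}P_{ij}(X,Y)\,\big(X^mU(Z)\big)^i\big(Y^lV(Z)\big)^j .$$
Then $F^*=(a(c-b))^{2D}Z^D(\theta Z-1)^{2D}F$ lies in $\mathcal O[X,Y,Z]$ and has degree less than $4D$ in $Z$.

A linear equation over $\mathcal O$ in unknowns from $\mathbb Z$ amounts to two equations over $\mathbb Z$, with coefficients larger by at most an absolute factor. We use Siegel's lemma in the following form: $q$ homogeneous equations over $\mathbb Z$ in $q'\ge2q$ unknowns, with coefficients at most $B$, have a nonzero integer solution bounded by $q'B$.

**Step 1: a polynomial in two variables.** We require each coefficient of $F^*$ as a polynomial in $Z$ to vanish at $(1,1)$ to order $15N$. This gives at most $1800DN^2$ equations over $\mathbb Z$ in $D^2N^2$ unknowns, with coefficients $e^{O(N+H)}$. Take $D=3600$ and apply Siegel's lemma. Different pairs $(i,j)$ contribute different monomials in $X,Y$, so $F^*\neq0$. Thus $F^*$ is admissible.

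Let $\xi$ be a coefficient of total degree less than $N$ in
$$F\big(\alpha(1+\tau_1),\beta(1+\tau_2),\lambda\big).\tag{8}$$
Since $u\alpha^m$ and $v\beta^l$ have size at most $|c|^3$, the size of $\xi$ is at most $|c|^{6N}e^{o(NH)}$. On the other hand, expand $F(X,Y,\lambda)$ in powers of $X-1$ and $Y-1$. By (7), the number $n^{O(N)}((a-c)(b-c))^D\xi/c^{7N}$ is an algebraic integer. Its size is less than $1$, so $\xi=0$. Lemma 6 now provides a polynomial $W$.

**Step 2: a curve of small height.** Degree, logarithmic Mahler measure and multiplicity at $(\alpha,\beta)$ are nonnegative and additive over the factors of $W$ in $\mathbb Z[X,Y]$. By averaging, $W$ has an irreducible factor $\Gamma$ with multiplicity $\nu\ge1$ at $(\alpha,\beta)$, degree $O(\nu)$ and coefficients of size $e^{o(\nu H)}$. It involves $Y$, since $h(\alpha)\gg H$.

The nonzero polynomial $\operatorname{Res}_Y(\Gamma,\Gamma_Y)\in\mathbb Z[X]$ has logarithmic Mahler measure $o(\nu^2H)$. It vanishes at $\alpha$ to order at least $\nu(\nu-1)$. As $h(\alpha)\gg H$, we get $\nu=1$, and then this resultant cannot vanish at $\alpha$ at all. Thus $\Gamma$ has degree $q=O(1)$ and coefficients of size $e^{o(H)}$, and
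$$\Gamma(\alpha,\beta)=0,\qquad\Gamma_Y(\alpha,\beta)\ne0.$$

**Step 3: a polynomial on the curve.** Write $n^q\Gamma(\alpha(1+\tau_1),\beta(1+\tau_2))=\sum\gamma_{ij}\tau_1^i\tau_2^j$. The $\gamma_{ij}$ are algebraic integers of size $|c|^{O(1)}$, with $\gamma_{00}=0$ and $\gamma=\gamma_{01}\neq0$. With $\tau_1=\gamma^2w$ and $\tau_2=\gamma\eta$, the equation $\Gamma=0$ becomes
$$\eta=-\sum_{2i+j\ge2}\gamma_{ij}\gamma^{2i+j-2}w^i\eta^j .$$
Solving recursively expresses $\tau_1,\tau_2$ as power series in $w$ without constant term. Their coefficients are algebraic integers. By the method of majorants, the coefficients of $w^i$ have size at most $|c|^{Ci}$, for an absolute integer $C\geq1$.

Choose an integer $0\le\mu\le q$ such that, in the variables $L=X-1+\mu(Y-1)$ and $Y$, the coefficient $\Gamma_0$ of $Y^q$ in $\Gamma$ is nonzero. Dividing a polynomial of degree $O(N)$ by $\Gamma$ leaves a remainder $\sum_{i<q}S_i(L)Y^i$ of degree $O(N)$. The division introduces a denominator $\Gamma_0^{O(N)}$ and multiplies sizes by $e^{o(NH)}$.

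Construct a new $F$, now with $P_{ij}\in\mathbb Z[X]$, such that the remainder of $F^*$ is divisible by $L^T$, where $T=(2C+9)N$. There are $8DqT$ equations in $D^2N$ unknowns. With $D=16q(2C+9)$, Siegel's lemma gives a nonzero solution of size $e^{o(NH)}$.

Let $\xi$ be the coefficient of $w^i$ in (8), where $i<N$. Its size is at most $|c|^{(C+3)N}e^{o(NH)}$. Computing $\xi$ from the remainder and using (7), we see that
$$(n\Gamma_0)^{O(N)}((a-c)(b-c))^D\,\xi/c^{(C+4)N}$$
is an algebraic integer. So again $\xi=0$. Hence $Q=\operatorname{Res}_Y(\Gamma,F^*)$, evaluated at $Z=\lambda$, vanishes at $X=\alpha$ to order at least $N$.

We claim that $Q\ne0$. Otherwise $F(X,Y_0,Z)=0$ for some nonzero $Y_0$ algebraic over $\mathbb C(X)$. Extend $\deg_X$ to $\mathbb C(X,Y_0)$.

As $Z\to1$, both $U$ and $V$ vanish simply and $U/V\to\theta$. The nonzero terms of $F$ with least $i+j$ therefore give a nontrivial equation for $\theta X^mY_0^{-l}$ whose coefficients are among the $P_{ij}$. Thus $\deg(X^mY_0^{-l})<N$. As $Z\to\infty$, we have $U/Z\to1$ and $ZV\to1/\theta$. The terms with greatest $i-j$ give $\deg(X^mY_0^{l})<N$ in the same way. Adding, we get $m<N$, which is false.

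The Sylvester determinant for $Q$ has $O(N)$ rows from $\Gamma$ and $O(1)$ rows from $F^*$, so $Q$ is admissible. Lemma 6 gives an admissible $W\in\mathbb Z[X]$ vanishing at $\alpha$ to order at least $N/2$. Then $h(\alpha)=o(H)$, a contradiction. ∎

## 5. Proof of Theorem 1

We show that $ab+1$ is a square when $c$ is large. Regularity then follows from Theorem 2, proved independently below, since (1) forces $4\mid n$. For fixed $a,b,c$ there are finitely many $d$, by Siegel's theorem on integral points of elliptic curves. This gives the last assertion of the theorem.

Suppose there is a sequence of counterexamples to the Conjecture with $c\to\infty$. We work in model (N) with $\mathcal O_i=\mathbb Z$ and $n=1$, so the constants of $R$ are the rational numbers. Take $s,t,x,y,z>0$.

In the $p$-chain, $x_i>0$ and $z_i=\sqrt{c/p-1}\,\sinh(\psi_0-i\psi)$, where $\sinh\psi=\sqrt{pc}$. Choose an even $i$ with $|\psi_0-i\psi|\le\psi$, so that $|z_i|<c$. By (5), $z_i$ is congruent to $z$ modulo $2c$. The two chains therefore reach the same value $\epsilon\zeta$, where $\epsilon=\pm1$ and $0<\zeta<c$. Let this happen at $i=2m$ in the $a$-chain and at $i=2l$ in the $b$-chain. By Proposition 1, $m$ and $l$ are fixed positive integers.

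Let $f=(\zeta^2-1)/c$ be the common term. Let $a',b'$ be its smaller neighbours $d_{i+\epsilon}$ in the two chains. Then $0\le f,a',b'<c$, and the positive integers $w_a=\sqrt{aa'+1}$ and $w_b=\sqrt{bb'+1}$ satisfy
$$2\zeta w_a=c+f-a-a',\qquad2\zeta w_b=c+f-b-b'.\tag{9}$$

The pairs $\{a,a'\}$ and $\{b,b'\}$ are disjoint. Indeed, $a'=b$ or $b'=a$ would make $ab+1$ a square. If $a'=b'$, then $a,b$ would be the roots of $(a',f,c)$, whose sum is at least $2c$. In particular $w_a\ne w_b$, by (9).

Put $M=2\epsilon m$, $L=2\epsilon l$ and $W_p=x_{i-1}=w_p+(1+\epsilon)p\zeta$. By (6) and (5),
$$M(M+1)a-Ma'+(M-L)f\equiv L(L+1)b-Lb',\tag{10}$$
$$W_a(ac)^{m-1}\asymp z/c\asymp W_b(bc)^{l-1}.\tag{11}$$
We cannot have $m=l=1$. That would give $W_a=W_b$, whereas $W_a<W_b$ if $\epsilon=1$, and $W_p=w_p$ if $\epsilon=-1$.

Write $\{a,a'\}=\{X_1,Y_1\}$ and $\{b,b'\}=\{X_2,Y_2\}$ with $X_i\ge Y_i$. If $f\ne0$, then $X_iY_i\preceq c/f$ by (9). If $Y_i=0$, then $X_i=c+f-2\zeta$. Note also that, for integers $p,q$, the constant $\gamma$ of Lemma 2 is an algebraic unit, irrational if $pq>0$.

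**Case I: $f\asymp c$.** Here $aa'$ and $bb'$ are constants. If $b'\ne0$, then $a,a',b,b'$ are all constants, contrary to Lemma 3. So $b'=0$, and $a,a'$ are positive constants. Then $f\sim\gamma c$ with $\gamma$ irrational, and
$$b=c+f-(c+f-a-a')/w_a\asymp c.$$
After this substitution, the coefficient of $f$ in (10) must vanish. Since $w_a\geq2$,
$$M-L=L(L+1)(1-1/w_a)>\max(L,0).$$
But (11) gives $m=2l$ if $\epsilon=1$, and $m=2l-1$ if $\epsilon=-1$. So $M-L=L$ or $M-L\le0$, a contradiction.

**Case II: $1\prec f\prec c$.** Here $f,Y_1,Y_2\prec\zeta$. If $Y_2=0$, then $Y_1\ne0$, and (10) gives $\zeta=\lambda X_1+O(Y_1+f)$ with $\lambda\in\mathbb Q^\times$. By Lemma 5, $Y_1^2+1$ is a square, which is absurd. Thus $Y_2\neq0$, and likewise $Y_1\ne0$.

Now $X_iY_i\sim c/(4f)$, and (10) is an equality. Together with Lemma 3, it gives $X_1\asymp X_2\succeq\zeta$. Put $B_i=X_i-Y_i-f$. Then $B_1=\lambda B_2+E$, where $\lambda\in\mathbb Q^\times$, $E\in R$ and $E\preceq Y_1+f$. The equations $\Phi(c,X_i,Y_i,f)=0$ give $B_i^2\equiv4(Y_if+1)$, so
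$$E(2\lambda B_2+E)\equiv4(Y_1f+1)-4\lambda^2(Y_2f+1).$$

Suppose $Y_1\succ1$. Both sides are then $\prec c$, hence equal. The right side is $\prec X_1$, so $E=0$ and $f(Y_1-\lambda^2Y_2)=\lambda^2-1$. This forces $Y_1=Y_2$, which is false.

So $Y_1,Y_2$ are constants and $\lambda=Y_2/Y_1\neq1$. Then $w_a^2-w_b^2=X_1Y_1-X_2Y_2\preceq f$. Also $w_a\succeq f$, because $X_1\succeq\zeta\asymp f\sqrt{X_1}$. Hence $w_a-w_b$ is a nonzero constant. By (9),
$$2(w_a-w_b)\zeta=(1/\lambda-1)X_1+O(f),$$
and Lemma 5 again makes $Y_1^2+1$ a square.

**Case III: $f$ is a nonzero constant.** Since $fY_i+1$ is a square, $Y_i\ne f$. If one $Y_i$ is a nonzero constant, then $X_i/c$ has an irrational limit. By (10), so has the other ratio, and both $Y_i$ are constants. Lemma 2(d) then gives $Y_1=Y_2$. So each $Y_i$ is zero or $\succ1$. If $a'=0$, then $a\sim c\sim b$ and $b'=0$, which is excluded. Hence $a,a'\succ1$ and $aa'\sim c/(4f)$.

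*Suppose $b'=0$.* Then $M(M+1)a-Ma'+2L(L+1)\zeta$ is constant, so $a\asymp a'$. The small root $p$ of $(f,a,a')$ is constant, and $\zeta\sqrt{fp+1}=f(a+a'-f)+1$ by (3). Substituting for $\zeta$ gives a linear relation between $a$ and $a'$ in which $a$ has a positive coefficient. Since $fp+1$ is a positive square, this contradicts Lemma 2(b).

Thus $1\prec a,a',b,b'\prec c$, $aa'\sim bb'$, and (10) is an equality.

*Suppose $a\asymp b$.* Then $m=l$ by (11), and $a'-b'=(M+1)(a-b)$. Therefore
$$2\zeta(w_a-w_b)=(M+2)(b-a),\qquad w_a^2-w_b^2=(a-b)\big(a'+(M+1)b\big).$$
Dividing shows that $(w_a+w_b)/\zeta$ lies in $R$, so it is constant. By (9), $a+a'+b+b'$ is then linear in $c$. This is impossible, since it is $\succ1$ and $\prec c$.

*Suppose $a\prec b$.* Then (10) gives $\epsilon=-1$, $a'\sim\lambda b$ and $b'\sim\lambda a$, where $\lambda=l(2l-1)/m$. Since $c\asymp ab$, (11) gives $m>l$ and $a^i\asymp b^j$, where $i=2m-l-1$ and $j=2l-m-1$. Hence $i,j>0$ and $\lambda>1$.

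We use the following fact. Let $\{f,X,Y\}$ be a Diophantine triple with $X,Y\succ1$ and $X^i\asymp Y^j$. Then $(4fX)^i/(4fY)^j$ tends to an algebraic unit. For $i=j$ the small root of $(f,X,Y)$ is constant, and this is Lemma 2(a). For $i>j$ the small root $Y'$ satisfies $4fY'\sim(4fY)/(4fX)$, and we use induction with $(X,Y',i-j,j)$. The case $i<j$ is symmetric.

Applying this to $\{f,a,a'\}$ and $\{f,b',b\}$ shows that $\lambda^{i+j}$ is a unit. This is impossible for a rational $\lambda>1$.

**Case IV: $f=0$.** From now on write $m,l$ for $\epsilon m,\epsilon l$. In terms of Chebyshev polynomials, $\epsilon z=T_{2m}(s)+cU_{2m-1}(s)$. With $\rho=m^2a+ms$, this expands as
$$\epsilon z=1+2c\rho+\tfrac23(m^2-1)(m^2a^2+2mas)c^2+\tfrac4{45}(m^2-1)(m^2-4)(m^2a^3+3ma^2s)c^3+\cdots,$$
where all coefficients after the first are even integers. Substitute $a=\rho/m^2-s/m$ and $s^2=1+ac$. Modulo $c^3$ we obtain
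$$\frac{\epsilon z-1}c\equiv2\rho+\tfrac23(m^2-1)\Big(\frac{\rho^2}{m^2}-1\Big)c+\big(\phi(m)ms+P_m(\rho)\big)c^2.\tag{12}$$
Here $P_m$ is an odd rational polynomial of degree at most three, and
$$\phi(m)=\frac{2(m^2-1)(4m^2-1)}{45m^2}$$
is nonnegative and strictly increasing in $|m|$.

The same formula holds with $l$, $t$ and $\rho'=l^2b+lt$. Comparing modulo $c$ and $c^2$ gives $\rho-\rho'=qc$ for a constant integer $q$, and
$$3q+(m^2-l^2)\Big(\frac{\rho^2}{m^2l^2}-1\Big)\equiv0.\tag{13}$$

If $m=l$, then $q=0$, which gives $c=-m(s+t)$. So $\epsilon=-1$ and $W_b-W_a=(t-s)(1-1/|m|)>0$. The recurrences (5) then yield a larger $z_0$ in the $b$-chain than in the $a$-chain, a contradiction.

So $m\ne l$. Then $a\prec b$ by (11), and $\rho^2\equiv\mu$ for a rational $\mu$ by (13). The full comparison of (12) now shows that $\phi(m)ms-\phi(l)lt$ is congruent to a rational combination of $\rho$ and $(\rho^2-\mu)/c$. All these terms are $\preceq c$. With $\eta=\rho/c\asymp s/c\prec1$, it follows that
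$$\phi(m)\,ms/c-\phi(l)\,lt/c=Q(\eta)+O(c^{-2})$$
for a rational polynomial $Q$ of degree at most two. Moreover,
$$(1+2ms/c)^2=1+4\eta+O(c^{-2}),\qquad(1+2lt/c)^2=1-4q+4\eta+O(c^{-2}).$$
Thus $\phi(m)\sqrt{1+4\eta}\pm\phi(l)\sqrt{1-4q+4\eta}$ agrees with a quadratic polynomial in $\eta$ up to $O(c^{-2})$. Its Taylor coefficients of orders three and four cannot both vanish, since $\phi(m)\ne\phi(l)$. Hence $\eta^4\preceq c^{-2}$, so $a$ is constant. But then $\rho^2\equiv\mu$ makes $s$ congruent to a constant, although $1\prec s\prec c$. ∎

## 6. Proofs of Theorems 2 and 3

For Theorem 3 we use model (P). There $b\succ1$: otherwise $b(ad+1)-a(bd+1)=b-a$ would express a nonzero constant as a difference of two nonconstant squares. For Theorem 2 we use model (N), built from a hypothetical sequence of counterexamples with $|c_i|>(2|n_i|)^i$.

In both models (4) holds, $ab+1=r^2$ with $r\in\mathcal M$, and $\Phi(a,b,c,d)\neq0$. Also $d\preceq c^C$ for an integer $C$, by Proposition 1 in model (N). We must prove (1).

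### 6.1. The exceptional quadruples

Suppose $b\asymp d$. The small root of $(b,c,d)$ is zero, so $d=b+c+2t$ for a suitable sign of $t$. If $a\succ1$, then $a,b$ are the roots of $(0,c,d)$. So $r^2=(c-d)^2-3$, which is impossible as $r\succ1$.

Thus $a$ is constant. Since $r^2s^2-a^2t^2\preceq c$, the element $w=rs-at$ is constant for a suitable sign of $r$. Now $x^2=(r+s)^2-1-2w$, so $w=-1/2$ and $x^2=(r+s)^2$. Squaring $at=rs+1/2$ gives $r^2+rs+s^2=a^2+3/4$. This is (1).

From now on $b\prec d$, so $d\succeq a^2c^3$ by Lemma 4. We shall reach a contradiction.

### 6.2. Comparing the two chains

Choose the signs of $x,y$ so that $d_1$ is the small root in each chain. In the $a$-chain, let $g=d_k$ be the first term $\preceq c$, and put $g'=d_{k+1}$. Let $g^*$ be the one of $g,g'$ with even index, and $g^\circ$ the other. Define $j,h,h',h^*,h^\circ$ likewise in the $b$-chain. By Lemma 1, $ag,bh\succ1$ and $g',h'\prec c$. Moreover,
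$$g(4ac)^k\sim d\sim h(4bc)^j,\tag{S}$$
$$\rho_a:=(k+1)g-kg'+k(k+1)a\ \equiv\ \rho_b:=(j+1)h-jh'+j(j+1)b,\tag{R}$$
$$\pm\sqrt{cg^*+1}\equiv z\equiv\pm\sqrt{ch^*+1}.\tag{Z}$$
We have $(ac)^k\prec ad\preceq(ac)^{k+1}$, and similarly for $j$. Hence $k\ge2$ and $j\le k\le2j$, with $k=j$ if $a\asymp b$.

Call $X$ *nearly linear* if $X=\lambda c+O(1)$ for a constant $\lambda$. This excludes $1\prec X\prec c$. The $a$-chain, and likewise the $b$-chain, has one of three types.

* **Type E:** $g'=0$. Then $g=a+c\pm2s$ and $\rho_a\equiv K^2a+2Ks$ with $K=\pm(k+1)$. Also $z\equiv\pm1$ for odd $k$, and $z\equiv\pm s$ for even $k$.
* **Type C:** $a,g'$ are nonzero constants. Then $g\asymp c$, and $\rho_a$ is nearly linear. The element $\sqrt{cg^*+1}$ is $\asymp\sqrt c$ for odd $k$, and nearly linear for even $k$.
* **Type G:** $ag'\succ1$. Then $agg'\preceq c$, so $g,g'\prec c$. Also $g^*\neq a$, since $ag^*+1$ is the square of an element of $\mathcal M$.

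**Lemma 7.** *In type C, suppose $g$ is linear in $c$, and put $K=k+1$. Then $d$ is a polynomial in $c$, proportional to $c^K+\eta c^{K-1}+\cdots$. With $\rho$ its constant term, we have*

(i) *$\rho=k^2a+2K\delta=(K+1)^2a+2K/\delta$ and $\eta=\frac K{2a}+\frac1\delta$, if $g'=a$ and $g=\delta^2c+2\delta$;*

(ii) *$\rho=K^2a-1/a$ and $\eta=\frac K{2a}-a$, if $ag'=-1$.*

*Proof.* The constant term is that of $\rho_a$. For $g=\gamma c+g_0$, the last recurrence in (5) gives $\eta=g_0/\gamma+(k+1/\gamma)/(2a)$. ∎

**Lemma 8.** *Let $\gamma\in\mathbb Q\setminus\{0,1,2,\frac12\}$. No positive power of $(\gamma-1)^2/\gamma$ is a power of $\gamma$.*

*Proof.* Write $\gamma=P/Q$ in lowest terms. Such a relation forces $|P-Q|=1$, and then $|P|=1$ or $|Q|=1$. ∎

**Lemma 9.** *Suppose $b\prec c$, the $b$-chain has type G, and $g^*=h^*=f\neq a$. Then $\Phi(a,b,c,f)=0$.*

*Proof.* Suppose not. Let $m\succ1$ be the larger of $b,f$, and $m_0$ the smaller of $a,f$. Lemma 4, applied to $\{a,b,f,c\}$, gives $c\succeq m_0^2m^3$. Also $h^\circ\sim c/(4bf)$.

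If $af\preceq1$, then $h^\circ\succeq b^2$, so $1\prec\rho_b\prec c$. This contradicts (R), because the $a$-chain has type C. Otherwise $g^\circ\sim c/(4af)\succeq m^2$, and (R) is an equality. Hence $g^\circ\asymp h^\circ$, $a\asymp b$ and $k=j$. Now (R) gives $g^\circ-h^\circ\preceq b\prec\sqrt{cf+1}$, contrary to Lemma 3. ∎

### 6.3. The case $b\prec c$

In type E we have $\rho_a\equiv K^2a+2Ks$, which is $\asymp s$, and similarly for $\rho_b$. So (R) excludes one chain of type E and one of type C. If both have type E, it gives $s\asymp t$, so $k=j$. For suitable signs it then reads $(k+1)(s+t)=-2c$, which is impossible.

**Both chains of type C.** Then $k=j$, we are in model (N), and $g-h$ is linear in $c$. If $g$ is not linear, Lemma 2(d) gives $g'=b$, $h'=a$, $g=h$, and (R) gives $a=b$. So Lemma 7 applies to both chains, and we equate their values of $\rho$ and $\eta$.

* If both are as in (ii), then $-1/K^2=ab=-K/2$, which is absurd.
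* If both are as in (i), then $ab=-K^2/(K+1)^2$, so $(K+1)^2r^2=2k+3$. By (Z), $k$ is even. Then $z_{k+1}=\pm s$ lies in both $R$ and $\mathcal M$, so $\mathcal M=R$. But a positive integer $2k+3\equiv3\pmod4$ is not a square in an imaginary quadratic field.
* Otherwise, by symmetry, $g'=-1/a\ne a$ and $h'=b$. For even $k$, (Z) gives $\sqrt{cg+1}\equiv\pm1$, so $g'=a$ by Lemma 2(c). For odd $k$, (Z) gives $g'=h'$, so $ab=-1$. Equating the $\eta$'s gives $2/\delta=K(a-b)-2a$, and equating the $\rho$'s then gives $a=b$.

So some chain has type G. If $b$ were constant, (Z) would force both chains to have type G and $g^*=h^*$. Lemmas 9 and 2 would then give $g^*\asymp c$. Hence $b\succ1$.

Let $e\sim c/(4ab)$ be the small root of $(a,b,c)$, so that $ae\succ1$. By (Z) and Lemma 9, three cases remain. We write (R) in the form (6) at the even index, with $M=k$ for even $k$ and $M=-k-1$ for odd $k$. Define $L$ from $j$ in the same way.

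**Case I: the $b$-chain has type E, $g^*=b$ and $g^\circ=e$.** By (R), $t=\lambda e+O(b)$ with $\lambda\in\mathbb Q^\times$. By Lemma 5, $a$ is constant and $\omega:=4a^2=(\gamma-1)^2/\gamma$, where $\gamma$ is a rational square. With $P=4ab$, it also gives $4ae\sim\gamma P^2$ and $4ah\sim4ac\sim\gamma P^3$. Thus $4bc\sim\gamma P^4/\omega$. By (S), $\omega^j$ is a power of $\gamma$, contrary to Lemma 8.

**Case II: $h^*=a$ and $h^\circ=e$.** Either the $a$-chain has type E and $k$ is even, or it has type C and $g'=a$. Put $K=0$ in the second situation. Then (R) gives
$$2Ks+Le-L(L+1)b=O(a).\tag{14}$$

Suppose $a\succ1$. Lemma 5 shows that $e$ is constant and $\omega:=4e^2=(\gamma-1)^2/\gamma$, with $\gamma$ a rational square. With $P=4ea$, we get $4eb\sim\gamma P^2$ and $4eg\sim4ec\sim\gamma P^3$. By (S), $\gamma^{k+1-2j}$ equals $\omega^{k-j+1}$ if $h=e$, and $\omega^{k-j}$ if $h=a$. Lemma 8 leaves only $k=j$ and $\gamma^{1-k}=1$, which is impossible.

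So $a$ is constant. As $s\asymp\sqrt{be}$, (14) gives $e\asymp b$ and $c\asymp b^2$. By (S),
$$2(k+1)=3L\ \text{ if }L>0,\qquad2(k+1)=3|L|-2\ \text{ if }L<0.\tag{15}$$
In particular $j\ge2$ and $L\ne-2$.

The small root $p$ of $(a,b,e)$ is constant, and we claim that $p=a$. By (3), $ws=a(b+e-a)+1$ with $w^2=ap+1$. If $w\neq0$, then (14) becomes a nontrivial linear relation between $b$ and $e$, so $p=a$ by Lemma 2(b). If $w=0$, then $e=a+p-b$, and (14) makes $s$ linear in $b$. But $s^2=4a(ab+1)(a-b)$, so $a^2=-1$ and again $p=a$.

Hence $e\sim\gamma b$ with $\omega:=4a^2=(\gamma-1)^2/\gamma$. With $P=4ab$ we have $4ac\sim\gamma P^2$ and $4bc\sim\gamma P^3/\omega$. Also $g/c$ tends to a power of $\gamma$, and $4ah$ is $\omega$ or $\sim\gamma P$. So (S) shows that
$$\omega^{j-1}\text{ or }\omega^j\text{ is a power of }\gamma.\tag{16}$$

Choose the sign of $s$ so that $s\sim(\gamma-1)b$. Then (14) gives $(2K+L)(\gamma-1)=L^2$. By Lemma 8, $\gamma\in\{2,\frac12\}$, so $2K$ is $L^2-L$ or $-2L^2-L$. Thus $K\neq0$, and $K=\pm(k+1)$ is odd. But (15) leaves only $L=4$, $K=6$.

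**Case III: $g^*=h^*=e$, $g^\circ=b$ and $h^\circ=a$.** Now (R) reads
$$(M-L)e=(L^2+L+M)b-(M^2+M+L)a.$$
If $k=j$, this gives $M=-2$ and $k=1$. So $k>j$ and $a\prec b$. The coefficient of $b$ is nonzero, since $k=j^2+j-1$ is incompatible with $2\le k\le2j$. Thus $e=\gamma b+\gamma'a\asymp b$, with $\gamma,\gamma'\in\mathbb Q$.

Since $a\prec r\prec b$, we cannot have $e=a+b\pm2r$. So the small root $p$ of $(a,b,e)$ is nonzero, and $a,p$ are constants. By (S), $2k=3j$ for even $j$ and $2k=3j-1$ for odd $j$. In particular $j\ge2$.

If $\gamma=-1$, then $2k+2=L^2$, which contradicts these values of $k$. So $p=a$, and Lemma 2(c) gives $\gamma'a^2=\gamma-1$. Therefore
$$a^2=-\frac{L(L+2)}{M^2+M+L}<0,$$
and so $\gamma<0$. But (16) holds as before, contrary to Lemma 8.

### 6.4. The case $b\asymp c$

The small root $e$ of $(a,b,c)$ now satisfies $e\preceq1/a$.

**Case I: $e=0$.** For suitable signs, $b=a+c-2s$ and $t=c-s$. We first show that both chains have type E.

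Suppose $a\prec c$. Then $b$ is not nearly linear, so the $b$-chain has type E by Lemma 2(a). With $J=\pm(j+1)$ we get $\rho_b\equiv J^2a-2J(J+1)s$, and $z\equiv\pm1$ or $\pm s$. For the $a$-chain, (R) excludes type C and (Z) excludes type G.

Suppose $a\asymp c$, so that $k=j$ and $g\asymp h$. If a chain has type G, then $g,g',h,h'$ are constants, and $g^*=h^*$ by (Z). By (R), $s$ is congruent to a constant, which must be $\pm1$. So both $a$ and $b$ have the form $\delta^2c+2\delta$, and Lemma 2(c) gives $g=g'=h=h'$. Then (R) gives $s\equiv0$, which is absurd.

With both chains of type E, (R) reads
$$(K^2-J^2)a+2(J^2+J+K)s\equiv0.$$
Both coefficients vanish. For $a\prec c$ this follows from $a\prec s\prec c$, and for $a\asymp c$ from $k=j$ and $s^2\equiv1$. Hence $K=J=-2$, contrary to $k\ge2$.

So $e\ne0$, and $a,e$ are constants. Then $b$, $t$ and $\rho_b$ are nearly linear, and $\sqrt{ch^*+1}$ is nearly linear or $\asymp\sqrt c$. By (R) and (Z), the $a$-chain has type C. Put $\omega=4a^2$ and $w=(b+c-a-e)/(2t)$. Then
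$$w^2=ae+1,\qquad b=2wt-c+a+e,\qquad t=wc\pm\sqrt{(ac+1)(ec+1)}.$$
Thus $t\sim\theta c$, where $\theta+1/\theta=2w$ and $\theta\ne\pm1$.

**Case II: the $b$-chain has type G.** Lemma 3 gives $\{h,h'\}=\{a,e\}$. By (S), $k+1=2j$, so $j\ge2$. By (Z), $g'=h^*$. By (R), $2jg-j(j+1)b$ is linear in $c$. So $b$ is linear in $c$, by Lemma 2(d), and there are two possibilities.

* *$e=a$.* Write $b=\delta^2c+2\delta$ and $g=\delta_1^2c+2\delta_1$, where $\delta_1\in\{\delta,-1/\delta\}$. Then (R) becomes $2(\delta_1-\delta)=(j-1)/\delta$, so $\delta^2=-(j+1)/2$. But (S) gives $\delta_1^2\omega^{j-1}=\delta^{2j}$, contrary to Lemma 8.
* *$ae=-1$.* Then $b=a+e-c$, and by (5), $d$ is a polynomial of degree $j$ in $bc$. So $\eta=j/a-ja$ in Lemma 7. This excludes (ii). In (i) it gives $1/\delta=-ja$ and $\delta=(2-j)a$, so $j\ge3$ and $e=-j(j-2)a$. Then (R) reads $(4j+1)a=(j+1)^2h+j^2h'$, whose right side is a negative multiple of $a$.

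**Case III: the $b$-chain has type E.** Choose the sign of $t$ so that $h=b+c+2t$. Put $J=j+1$, and let $g\sim\gamma c$. By (S), $k=2j$ and
$$\gamma\omega^j=(1+\theta)^2\theta^{2j}.\tag{17}$$
By (R), $(2j+1)g-2J(Jw+1)t$ is linear in $c$.

Suppose $e\ne a$. Then $t$ is quadratic over the rational functions of $c$. Applying the conjugation $t\mapsto2wc-t$ to both chains gives (17) again, with $1/\theta$ in place of $\theta$. In this second equation $\gamma$ is inverted if $Jw\neq-1$, and unchanged otherwise.

* If $Jw\ne-1$, comparison of radicals gives $g'=e$, $\gamma=\theta^{\pm2}$ and $(2j+1)w=\pm J(Jw+1)$. The two forms of (17) give $\theta^{4j+2\mp4}=1$. So the negative rational number $w=-J/(J^2\mp(2J-1))$ must be $-1/2$. This holds for no $J\geq2$.
* If $Jw=-1$, they give $\theta^{4j+2}=1$. Hence $w=-1/2$, $j=1$ and $ae=-3/4$. By (Z) and Lemma 2(c), $g=\delta^2c+2\delta$ and $g'=a$. Then (R) gives $e=3\delta/2$, so $ae=\frac34(\delta^2-1)$. This forces $\delta=0$, which is impossible.

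Finally suppose $e=a$, so that $t=\theta c+\epsilon$ with $\epsilon=\pm1$. By (Z) and Lemma 2(c), $g'=a$ and $g=\theta_1^2c+2\epsilon\theta_1$, where $\theta_1\in\{\theta,-1/\theta\}$. Now (R) and (17) become
$$(2j+1)\theta_1+j^2(\theta-1/\theta)=J^2\theta+J,\qquad\theta_1^2(\theta-1)^{2j}(\theta+1)^{2j-2}=\theta^{4j}.$$
The second equation makes $1/\theta$ an algebraic integer. If $\theta_1=-1/\theta$, the first makes $1/\theta$ imaginary quadratic with trace $-1/J$, a contradiction. If $\theta_1=\theta$, it gives $1/\theta=-(j+1)/j^2$. Then $j=1$ and $\theta=-1/2$, which fails the second equation.

All cases are excluded, and Theorem 2 is proved.

In model (P), $a$ is constant in (1). Since $u^2+uv+v^2$ is constant and splits into two independent linear forms, it must be zero. So $a^2=-3/4$ and $v=\zeta_3^{\pm1}u$, which proves Theorem 3. ∎

*Proof of the Corollary.* By Siegel's theorem, only finitely many $D(n)$-quadruples in $\mathcal O$ have bounded $|c|$. Condition (1) forces $4\mid n$, which gives the first assertion. It also gives $2a(b+c+d)=4a^2-3n$, so $2a\mid3n$. Over $\mathbb Z$ this bounds $a$, and hence $u$ and $v$.

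Conversely, (1) implies $bc+n=((uv+n/2)/a)^2$, and similarly for $bd+n$ and $cd+n$. For fixed $a,n$ and large $|u|$, it therefore yields a $D(n)$-quadruple. This quadruple is irregular, because the term $4abcd$ dominates the regularity equation.

Take $n=4$ and the field $\mathbb Q(\sqrt{-D})$, with $D$ squarefree. If $D\ne3$, let $a=1$, $u=2p-2q\sqrt{-D}$ and $v=4q\sqrt{-D}$, where $(p,q)$ runs through the solutions of $p^2-3Dq^2=1$. If $D=3$, let $a=\sqrt{-3}$ and $v=\zeta_3u$, with $u\equiv1\pmod3$. ∎
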